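# Blowup of every periodic solution of the Hou–Luo model with nonconstant temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth periodic solution of the Hou–Luo model blows up in finite time if and only if its initial temperature is nonconstant. No symmetry, sign or size condition is needed, and the lifespan has an explicit bound independent of the initial vorticity. On the line, an open dense set of compactly supported data blows up forward in time, and every such datum with nonconstant temperature blows up in at least one time direction. We also show that $\int\|\omega\|_\infty\,dt$ diverges at every singularity, answering a question of Choi, Hou, Kiselev, Luo, Šverák and Yao.

## 1. Introduction

The Hou–Luo model [10, 13] for the boundary dynamics of the axisymmetric Euler equations is

$$
\omega_t+u\omega_x=\theta_x,\qquad \theta_t+u\theta_x=0,\qquad u_x=H\omega, \tag{1.1}
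$$

where $Hg(x)=\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{g(\xi)}{x-\xi}\,d\xi$. We work in the two settings of [7]:

- On $\mathbb T=\mathbb R/2\pi\mathbb Z$, we take $\omega_0,\theta_0\in C^\infty(\mathbb T)$ and $u$ of mean zero. Other periods reduce to this one by scaling.
- On $\mathbb R$, we take $\omega_0,\theta_0'\in C_c^\infty(\mathbb R)$ and $u=\frac1\pi\log|\cdot|*\omega$.

We use the standard local theory (see [7, §2.1] and [10]). There is a unique smooth solution on a maximal interval $(-T_-,T_+)$, and

$$
T_+<\infty\quad\Longrightarrow\quad\int_0^{T_+}\|u_x\|_\infty\,dt=\infty. \tag{1.2}
$$

### Previous results

Choi, Hou, Kiselev, Luo, Šverák and Yao [7] proved blowup when $\omega_0$ and $\theta_0'\not\equiv0$ are odd, and nonnegative on a half-period or half-line. Do, Kiselev and Xu [9] extended this to perturbed Biot–Savart laws.

Chen, Hou and Huang [6] gave a computer-assisted proof of asymptotically self-similar blowup, stable under small odd perturbations. Huang, Qin, Wang and Wei [12] constructed an exact self-similar profile analytically. Huang and Li [11] recently proved its finite-codimensional stability, and obtained asymptotically self-similar blowup from certain odd $C_c^\infty$ data. The corresponding scenario for the full Euler and Boussinesq equations was established by Chen and Hou [5].

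All these results concern special symmetric data. To my knowledge, it was not known which data blow up in general. It was also asked in [7, §2.1] whether $u_x$ can be replaced by $\omega$ in (1.2).

### New results

**Theorem 1 (classification on the circle).** *Let $\omega_0,\theta_0\in C^\infty(\mathbb T)$ and $\kappa=\frac1{2\pi}\int_{\mathbb T}|\theta_0'|\,dx$. If $\theta_0$ is nonconstant, the solution blows up in both time directions, and*

$$
T_++T_-\le 17\,\kappa^{-1/2}.
$$

*If $\theta_0$ is constant, then $T_+=T_-=\infty$.*

The exponent $-1/2$ is forced by scaling.

**Theorem 2 (the line).** *Let $\omega_0,\theta_0'\in C_c^\infty(\mathbb R)$. Suppose there is one point $a$ with*

$$
\theta_0'(a)\ne0\quad\text{and}\quad\omega_0(a)\,\theta_0'(a)\ge0. \tag{1.3}
$$

*Then $T_+<\infty$. Consequently, $T_+<\infty$ for an open dense set of pairs $(\omega_0,\theta_0')\in C_c^\infty\times C_c^\infty$, and $T_+=T_-=\infty$ if and only if $\theta_0$ is constant.*

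**Theorem 3 (vorticity criterion).** *In either setting, if $T_+<\infty$, then $\int_0^{T_+}\|\omega\|_\infty\,dt=\infty$.*

These theorems do not describe the profile of the singularity. On the line, I do not decide forward blowup for the nowhere dense class of data with nonconstant $\theta_0$ that fail (1.3).

### Method and credit

Along particle paths, the derivative of $u_x$ is $H\theta_x-Q$, where $Q$ is quadratic in $\omega$. The positivity of this quadratic expression was found by Bauer, Kolev and Preston [2], and was used by Preston and Washabaugh [14] to prove blowup for the Wunsch equation.

We use the stronger fact that $Q$ is exactly the square of a Littlewood–Paley $g^*$-function. It therefore controls averages of $\omega$ and $u_x$ against any density, at the cost of the entropy of that density. This is a dual form of the subgaussian square-function estimates of Chang, Wilson and Wolff [3]; see also [1]. We apply it to the transported density $|\theta_x|$. An entropy of $\theta_x$ was used in [7] for the simpler model of [8].

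The proof of Theorem 3 uses the quasisymmetry of flows of Zygmund vector fields, which goes back to Reimann [15]. The forms of these facts that we need are proved below.

## 2. An identity for the strain

Write $v=u_x$, $\rho=|\theta_x|$ and $\rho_\pm=\max(\pm\theta_x,0)$. Let $X(a,t)$ be the flow of $u$. Then

$$
\theta_x(X,t)X_a=\theta_0'(a),\qquad \partial_t[\omega(X,t)]=\theta_x(X,t),\qquad \partial_t\log X_a=v(X,t). \tag{2.1}
$$

For $\sigma\in\{\rho_+,\rho_-,\rho\}$, the measure $\sigma\,dx$ is therefore transported by the flow. Its mass is constant, and for smooth $g$,

$$
\frac d{dt}\int g\sigma\,dx=\int(g_t+ug_x)\,\sigma\,dx. \tag{2.2}
$$

For every real $c\neq0$, the system is invariant under

$$
(\omega,\theta)(x,t)\mapsto\big(c\,\omega(x,ct),\ c^2\theta(x,ct)\big). \tag{2.3}
$$

On $\mathbb T$ the mean of $\omega$ is conserved, because $\int\omega H\omega=0$. Subtracting it does not affect $u$ or $\theta$, so we assume it is zero.

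We denote harmonic extensions to the upper half-plane $\mathbb H$ by the same letters, and write $z=x+iy$, $\zeta=\xi+i\eta$. On the line, $u(z)=\frac1\pi\int\log|z-\xi|\,\omega(\xi)\,d\xi$. In both settings $u_x=v$ and $u_y=\omega$ in $\mathbb H$, and the functions

$$
F=v-i\omega,\qquad G=H\theta_x-i\theta_x
$$

are holomorphic. In the periodic case they and their derivatives are $O(e^{-y})$. On the line,

$$
F(z)=\frac1\pi\int\frac{\omega(\xi)}{z-\xi}\,d\xi,\qquad G(z)=\frac1\pi\int\frac{\theta_x(\xi)}{z-\xi}\,d\xi. \tag{2.4}
$$

**Lemma 4.** *In the closed upper half-plane,*

$$
F_t+(u+iy\bar F)F'=G+\Psi,\qquad \Psi(z)=-\frac2\pi\int_{\mathbb H}\frac{\eta^2|F'(\zeta)|^2}{(z-\zeta)(z-\bar\zeta)}\,d\xi\,d\eta. \tag{2.5}
$$

*In particular, on the real axis,*

$$
v_t+uv_x=H\theta_x-Q,\qquad Q(x)=\frac2\pi\int_{\mathbb H}\frac{\eta^2|F'(\zeta)|^2}{|x-\zeta|^2}\,d\xi\,d\eta\ge0. \tag{2.6}
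$$

*Proof.* Put $\Phi=F_t+(u+iy\bar F)F'-G$. Since $\bar\partial u=\bar F/2$ and $\bar\partial y=i/2$, we have $\bar\partial(u+iy\bar F)=iy\overline{F'}$. Hence $\bar\partial\Phi=iy|F'|^2$. On the real axis, $\operatorname{Im}\Phi=0$ by (1.1).

The function $\Psi$ is continuous up to the real axis and real there. It can be written as

$$
\Psi(z)=\frac1\pi\int_{\mathbb H}\Big(\frac1{z-\zeta}-\frac1{z-\bar\zeta}\Big)\,i\eta|F'(\zeta)|^2\,d\xi\,d\eta,
$$

so $\bar\partial\Psi=iy|F'|^2$ in $\mathbb H$. By reflection, $\Phi-\Psi$ extends to an entire function.

On the line, (2.4) shows that $\Phi\to0$ as $|z|\to\infty$. Also $|\Psi(z)|\le C\int_{\mathbb H}(1+|\zeta|)^{-3}|z-\zeta|^{-1}\,d\xi\,d\eta\to0$.

In the periodic case both functions are periodic, and $\Phi\to0$ as $y\to\infty$. Cauchy–Schwarz in $\xi$ gives $|\Psi|\le C\int_0^\infty\eta^2e^{-2\eta}|y^2-\eta^2|^{-1/2}d\eta\to0$.

In both cases Liouville's theorem gives $\Phi=\Psi$. Taking real parts at $y=0$ gives (2.6). ∎

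The Poisson kernel is $\eta/(\pi|x-\zeta|^2)$. So for bounded $\sigma\ge0$, Fubini's theorem gives

$$
\int Q\sigma\,dx=2\int_0^\infty\!\!\int y\,|F'(z)|^2\sigma(z)\,dx\,dy. \tag{2.7}
$$

In the periodic case, $\sigma$ is periodic and both $x$-integrals are over one period.

## 3. Proof of Theorem 1

Let $\langle\cdot\rangle$ denote the mean in $x$ over $\mathbb T$.

**Lemma 5.** *Let $\sigma\ge0$ be continuous on $\mathbb T$ and not identically zero. Let $h=c_1v+c_2\omega$ with $c_1,c_2\in\mathbb R$. Then*

$$
\langle h\sigma\rangle^2\le2(c_1^2+c_2^2)\,\langle Q\sigma\rangle\,\Big\langle\sigma\log\frac\sigma{\langle\sigma\rangle}\Big\rangle .
$$

*Proof.* By uniform approximation we may assume that $\sigma$ is smooth and positive. Suppose $\varphi(x,y)$ is periodic in $x$ and converges exponentially fast, with its derivatives, to a constant $\varphi_\infty$ as $y\to\infty$. Two integrations by parts give

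$$
\langle\varphi(\cdot,0)\rangle-\varphi_\infty=\int_0^\infty y\,\langle\Delta\varphi\rangle\,dy.
$$

Apply this to $h(z)\sigma(z)$ and to $\sigma(z)\log\sigma(z)$:

$$
\langle h\sigma\rangle=2\int_0^\infty y\,\langle\nabla h\cdot\nabla\sigma\rangle\,dy,\qquad \Big\langle\sigma\log\frac\sigma{\langle\sigma\rangle}\Big\rangle=\int_0^\infty y\,\Big\langle\frac{|\nabla\sigma|^2}\sigma\Big\rangle\,dy.
$$

The Cauchy–Riemann equations give $|\nabla h|^2=(c_1^2+c_2^2)|F'|^2$. The claim follows from Cauchy–Schwarz and (2.7). ∎

Suppose $\kappa>0$. By (2.3) we may assume $\kappa=1$. Then $\langle\rho\rangle=1$ at all times, and $\langle\rho_\pm\rangle=\frac12$ because $\theta$ is periodic. Define

$$
Z=\langle2\omega\theta_x-v\rho\rangle,\qquad D=\langle Q\rho\rangle,\qquad R=\langle\rho^2\rangle\ge1.
$$

By (2.2), (2.6) and $\|H\theta_x\|_2=\|\theta_x\|_2$,

$$
Z'=2R+D-\langle\rho H\theta_x\rangle\ge D+R. \tag{3.1}
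$$

Next, $Z=\langle(2\omega-v)\rho_+\rangle+\langle(-2\omega-v)\rho_-\rangle$. Apply Lemma 5 to each term, and then Cauchy–Schwarz to the sum:

$$
Z^2\le10\,D\sum_\pm\langle\rho_\pm\log(2\rho_\pm)\rangle=10\,D\,\langle\rho\log(2\rho)\rangle\le10\,D\log(2R).
$$

The last step is Jensen's inequality for the probability density $\rho$.

We have $\log s\le\frac2e\sqrt s$ and $D\sqrt R\le\frac2{3\sqrt3}(D+R)^{3/2}$. With (3.1), these give

$$
Z^2\le\frac{40\sqrt2}{3\sqrt3\,e}\,(Z')^{3/2}\le(2.1)^2\,(Z')^{3/2}.
$$

Thus $Z'\ge\max\{1,(|Z|/2.1)^{4/3}\}$ throughout $(-T_-,T_+)$, and

$$
T_++T_-\le\int_{-\infty}^\infty\frac{ds}{\max\{1,(|s|/2.1)^{4/3}\}}=8\cdot2.1<17.
$$

If $\theta_0$ is constant, then $\|\omega\|_\infty$ is conserved. Theorem 3, proved next, gives $T_+=\infty$. Applying (2.3) with $c=-1$ gives $T_-=\infty$. ∎

## 4. Proof of Theorem 3

Put $\Omega(t)=\|\omega(t)\|_\infty$. Suppose that $T=T_+<\infty$ and $\int_0^T\Omega<\infty$. We regard periodic functions as functions on $\mathbb R$, and write $v_I$ for the mean of $v$ over an interval $I$. Then

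$$
\frac d{dt}\log|X(I)|=v_{X(I)}. \tag{4.1}
$$

**Step 1: distortion of intervals.** Since $H$ is bounded from $L^\infty$ to BMO,

$$
|v_I-v_J|\le C\Omega\,\big(1+\log(|J|/|I|)\big)\qquad\text{for }I\subset J. \tag{4.2}
$$

On the line, let $J_0$ be an interval containing the supports of $\omega_0$ and $\theta_0'$. Then $\omega(t)$ is supported in $X(J_0)$. The length $\ell$ of this interval satisfies $\ell'\le\ell^{1/2}\|\omega\|_2\le\ell\Omega$, so it stays bounded.

Hence $\|v\|_2\le C\Omega$ in both settings, with the norm taken over one period on $\mathbb T$. Combining this with (4.2), for every interval $I$,

$$
|v_I|\le C\Omega\,\big(1+\log_+(1/|I|)\big). \tag{4.3}
$$

Move the origin of time close enough to $T$ that $\exp(C\int_0^T\Omega)\le4/3$ for the constants in (4.2) and (4.3). Restart the flow there, and let $\omega_0,\theta_0$ denote the new data. From (4.1)–(4.3) and Gronwall's inequality,

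$$
\frac34\le\frac{1+\log(|X(J)|/|X(I)|)}{1+\log(|J|/|I|)}\le\frac43\quad(I\subset J),\qquad |X(I)|\ge e^{-1/3}|I|^{4/3}\quad(|I|\le1). \tag{4.4}
$$

Take distinct labels $a,b,c$ and set $r=|X(c)-X(a)|/|X(b)-X(a)|$. Let $J$ be their convex hull. By (4.4),

$$
\frac{|c-a|}{|J|}\le C\min(r,1)^{3/4},\qquad \frac{|J|}{|b-a|}\le C(1+r)^{4/3}.
$$

Therefore

$$
\frac{|c-a|}{|b-a|}\le C\max(r^{3/4},r^{4/3}). \tag{4.5}
$$

**Step 2: the Hilbert transform in Lagrangian variables.** Let $[g]=\sup_{a\ne b}|g(a)-g(b)|/|a-b|^{1/2}$ and $h(t)=[\omega\circ X]$. We claim that

$$
[v\circ X]\le Ch. \tag{4.6}
$$

Put $x=X(a)$, $x'=X(b)$, $d=|x-x'|$ and $\psi(r)=\max(r^{3/8},r^{2/3})$. By (4.5),

$$
|\omega(\xi)-\omega(x)|\le Ch\,|a-b|^{1/2}\,\psi(|\xi-x|/d)\qquad(\xi\in\mathbb R).
$$

The same holds with $x'$ in place of $x$. With $J=(x-2d,x+2d)$, the usual splitting of the singular integral gives

$$
\begin{aligned}
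\pi|v(x)-v(x')|\le{}&\int_J\frac{|\omega(\xi)-\omega(x)|}{|\xi-x|}\,d\xi+\int_J\frac{|\omega(\xi)-\omega(x')|}{|\xi-x'|}\,d\xi\\
&+(\log3)\,|\omega(x)-\omega(x')|+2d\int_{J^c}\frac{|\omega(\xi)-\omega(x)|}{|\xi-x|^2}\,d\xi.
\end{aligned}
$$

Since $\int_0^3\psi(r)r^{-1}dr$ and $\int_2^\infty\psi(r)r^{-2}dr$ are finite, (4.6) follows.

**Step 3: a linear Gronwall inequality.** Let $\Gamma(t)=1+\int_0^th$. By (2.1) and (4.6), $[\log X_a]\le C\Gamma$.

By (4.4) and the mean value theorem, every interval of length $\Gamma^{-2}$ contains a label where $X_a\ge e^{-1/3}\Gamma^{-2/3}$. On such an interval $\log X_a$ oscillates by at most $C$. Hence $1/X_a\le C\Gamma^{2/3}$ everywhere.

By (2.1),

$$
\omega\circ X=\omega_0+\theta_0'P,\qquad P(a,t)=\int_0^t\frac{d\tau}{X_a(a,\tau)}.
$$

Since $\Gamma$ is nondecreasing and the integrand is positive, for $0<t<T$ we have

$$
P\le C\Gamma,\qquad[\log P]\le C\Gamma,\qquad|\theta_0'|P\le\Omega(t)+\Omega(0).
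$$

Given two labels, name them so that $P(a)\ge P(b)$. Using $1-1/s\le\log s$,

$$
|\theta_0'(a)P(a)-\theta_0'(b)P(b)|\le|\theta_0'(a)|P(a)\log\frac{P(a)}{P(b)}+|\theta_0'(a)-\theta_0'(b)|\,P(b).
$$

It follows that $\Gamma'=h\le C(1+\Omega)\Gamma$. Thus $\int_0^Th<\infty$.

Finally, compare $v$ with its mean over $X(I)$, where $|I|=1$. By (4.3), (4.4) and (4.6), $\|v\|_\infty\le C(\Omega+h)$. This is integrable on $[0,T)$, contradicting (1.2). ∎

## 5. Proof of Theorem 2

On the line there is no largest length scale, so we must also control how fast particles separate. Assume that $\theta_0$ is nonconstant and $T_+=\infty$. We will show that (1.3) fails at every point.

By (2.3) we may assume that $d\mu=|\theta_0'|\,da$ is a probability measure. Its image under $X(\cdot,t)$ is $\rho\,dx$. Set

$$
D=\int Q\rho\,dx,\qquad R=\int\rho^2dx,\qquad A(t)=1+\int_0^tD.
$$

Constants $C$ may depend on the solution, but not on times, points or labels.

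### 5.1. Estimates above one point

Fix a time and a point $x\in\mathbb R$. For $s\in\mathbb R$ write

$$
f(s)=F(x+ie^s)=\lambda(s)-i\beta(s),
$$

with $\lambda,\beta$ real. Since $u_y=\omega$, integration by parts gives

$$
u(x+ie^s)-u(x)=e^s\big(\beta(s)-\gamma(s)\big),\qquad\gamma(s)=\int_{-\infty}^se^{s'-s}\beta_s(s')\,ds'. \tag{5.1}
$$

**Lemma 6.** *The following estimates hold.*

*(a) The $L^2(ds)$ and $L^\infty$ norms of $f_s$ and $\gamma$ are at most $C\sqrt{Q(x)}$. In particular, $|f(s)-f(s')|\le C\sqrt{Q(x)|s-s'|}$.*

*(b) If $|x'-x|\le y$, then $|F(x'+iy)-F(x+iy)|\le C\sqrt{Q(x)}$.*

*(c) If $d=|x'-x|>0$, then*

$$
\Big|\frac{u(x')-u(x)}{x'-x}-v(x+id)\Big|\le C\sqrt{Q(x)}+C\sqrt{Q(x')}.
$$

*(d) $\displaystyle\sup_{y>0}|\Psi(x+iy)|+\int_0^\infty\big(\operatorname{Re}\Psi(x+iy)\big)_+\frac{dy}y\le CQ(x)$.*

*Proof.* Take $x=0$ and write $Q=Q(0)$. The measure $d\nu=\frac2\pi\eta^2|\zeta|^{-2}|F'|^2d\xi\,d\eta$ has mass $Q$. Let $\mathcal B_\zeta$ be the disc with centre $\zeta$ and radius $\eta/2$. In the cone $|\xi|\le\eta$, subharmonicity of $|F'|^2$ gives

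$$
|\zeta|^2|F'(\zeta)|^2\le C\nu(\mathcal B_\zeta)\le CQ. \tag{5.2}
$$

A point $\zeta'$ lies in $\mathcal B_\zeta$ only if $|\zeta|/2\le|\zeta'|\le3|\zeta|/2$. Integrating the first inequality of (5.2) along a ray with respect to $dr/r$ therefore gives

$$
\int_0^\infty|F'(re^{i\phi})|^2\,r\,dr\le CQ\qquad(\pi/4\le\phi\le3\pi/4). \tag{5.3}
$$

These two bounds prove (b) and the bounds on $f_s$ in (a). Young's convolution inequality gives the bounds on $\gamma$. For (c), apply (5.1) at $x$ and at $x'$ with $e^s=d$. Then use (a), (b) and $u_x=v$ on the segment from $x+id$ to $x'+id$.

For (d), put $\zeta=re^{i\phi}$ and $\tau=y/r$. Then

$$
\Psi(iy)=-\int j\,d\nu,\qquad j=\frac{|\zeta|^2}{(iy-\zeta)(iy-\bar\zeta)}=\frac1{1-\tau^2-2i\tau\cos\phi}.
$$

We have $|j|\le|\zeta|/|iy-\zeta|$, which is at most $3$ outside $\mathcal B_{iy}$. Inside $\mathcal B_{iy}$, the density of $\nu$ is at most $CQ/y^2$ by (5.2). So $|\Psi(iy)|\le CQ$.

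For fixed $\zeta$,

$$
\int_0^\infty(-\operatorname{Re}j)_+\frac{dy}y=\int_1^\infty\frac{\tau^2-1}{(\tau^2-1)^2+4\tau^2\cos^2\phi}\,\frac{d\tau}\tau\le C\Big(1+\log\frac1{|\cos\phi|}\Big).
$$

The right side is bounded outside the cone. Its $\nu$-integral over the cone is at most $CQ$ by (5.3). This proves (d). ∎

### 5.2. Estimates along one particle

For a label $a$ and $T\ge2$, put

$$
q_a(t)=Q(X(a,t),t),\qquad N_a(T)=\Big(T+T\int_0^Tq_a\,dt\Big)^{3/4}.
$$

**Lemma 7.** *For $a,b\in\operatorname{supp}\mu$, $T\ge2$ and $0\le t_0\le T$,*

$$
\log\big(2+|X(a,T)-X(b,T)|\big)\le CN_a(T)+CN_b(T), \tag{5.4}
$$

$$
|\omega(X(a,T)+i,T)|\le\frac{1+\|\omega(t_0)\|_1}T+C\int_{t_0}^Tq_a\,dt+C\sqrt{q_a(T)N_a(T)}. \tag{5.5}
$$

*Proof.* Define $f,\lambda,\beta,\gamma$ as above, with the moving base point $x=X(a,t)$. At $z=x+iy$ with $y=e^s$, formula (5.1) gives

$$
u(z)+iy\bar F-u(x)=iy(\lambda+i\gamma).
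$$

Since $f_s=iyF'$, equation (2.5) becomes

$$
f_t+\lambda f_s=G+S,\qquad S=\Psi-i\gamma f_s. \tag{5.6}
$$

By (2.4) and Lemma 6,

$$
|f|\le\|\omega(t)\|_1e^{-s},\qquad|G|\le e^{-s},\qquad\|S\|_\infty+\int_{\mathbb R}(\operatorname{Re}S)_+\,ds\le Cq_a. \tag{5.7}
$$

Let $\lambda^*(t)=\sup_{s\ge\log T}\lambda(s,t)\ge0$. We first prove

$$
\int_0^T\lambda^*\,dt\le CN_a(T). \tag{5.8}
$$

Put $\alpha=1+\int_0^Tq_a$ and $k=\sqrt{\alpha/T}$. Fix a smooth nondecreasing $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Define

$$
m(t)=\int_{\log T}^\infty\chi(\lambda/k)\,ds.
$$

Since $kT\ge1$, (5.7) gives $m(0)\le C$.

The real part of (5.6) is a forced Burgers equation for $\lambda$. The flux associated with $\chi(\lambda/k)$ is $\int_0^\lambda\frac pk\chi'(\frac pk)\,dp$, which lies in $[0,2k]$. Hence

$$
m'\le2k+\frac Ck\Big(\frac1T+q_a\Big),
$$

and so $m\le C\sqrt{T\alpha}$ on $[0,T]$.

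Every $s\ge\log T$ is within distance $m+1$ of a point where $\lambda\le2k$. By Lemma 6(a),

$$
\lambda^*\le2k+C(T\alpha)^{1/4}\sqrt{q_a}.
$$

Since $\int_0^T\sqrt{q_a}\le\sqrt{T\alpha}$, integration gives (5.8).

Now let $d(t)=|X(a,t)-X(b,t)|$. Whenever $d\ge T$, Lemma 6(c) gives

$$
(\log d)'\le\lambda^*+C\sqrt{q_a}+C\sqrt{q_b}.
$$

Since $d(0)\le C$ and $\log T\le CN_a(T)$, this proves (5.4).

For (5.5), solve $\dot s=\lambda(s,t)$ backward in time from

$$
s(T)=2\log T+\int_0^T\lambda^*\,dt\le CN_a(T).
$$

The solution exists on $[0,T]$ because $\lambda$ is smooth and bounded there. As long as $s\ge\log T$ we have $\dot s\le\lambda^*$. By continuity, $s(t)\ge2\log T$ on all of $[0,T]$. Integrating (5.6) along this curve and using (5.7),

$$
|f(s(T),T)|\le\frac{\|\omega(t_0)\|_1}{T^2}+\frac1T+C\int_{t_0}^Tq_a\,dt.
$$

Finally, $|f(0,T)-f(s(T),T)|\le C\sqrt{q_a(T)N_a(T)}$ by Lemma 6(a). ∎

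### 5.3. The entropy inequality on the line

Put $K=\iint\log(2+|x-x'|)\,\rho(x)\rho(x')\,dx\,dx'$.

**Lemma 8.** $\displaystyle\int|\omega(x)-\omega(x+i)|\,\rho(x)\,dx\le C\sqrt{D\,\big(\log(2+R)+K\big)}.$

*Proof.* Split $\rho$ according to the sign of $\omega(x)-\omega(x+i)$. It then suffices to bound $\int(\omega(x)-\omega(x+i))\sigma(x)\,dx$ for measurable $\sigma$ with $0\le\sigma\le\rho$ and $\int\sigma>0$.

We have $\int_0^\infty2p^2e^{-2|p|y}\min(2y,1)\,dy=1-e^{-|p|}$. By Plancherel's theorem, the integral to be bounded equals

$$
\int_{\mathbb H}\min(2y,1)\,\nabla\omega\cdot\nabla\sigma\,dx\,dy.
$$

Let $\mathcal E(y)=\int\sigma(x+iy)\log\sigma(x+iy)\,dx$. Locally uniformly in $y>0$, the extension of $\sigma$ is comparable to $(1+x^2)^{-1}$, and its derivatives are $O((1+x^2)^{-1})$. We may therefore differentiate under the integral, and obtain $\mathcal E''=\int|\nabla\sigma|^2/\sigma\,dx$. By Cauchy–Schwarz and (2.7), the square of our integral is at most

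$$
D\int_0^\infty\min(2y,1)\,\mathcal E''(y)\,dy.
$$

Jensen's inequality gives

$$
\mathcal E(y)\le\int\rho(x+iy)\log\big(1+\rho(x+iy)\big)\,dx\le\log(1+R).
$$

So $\mathcal E$ is convex and bounded above, and hence nonincreasing. It follows that

$$
\int_0^\infty\min(2y,1)\,\mathcal E''\,dy=2\int_0^{1/2}\!\!\int_\tau^\infty\mathcal E''\,dy\,d\tau\le2\log(1+R)-2\mathcal E(\tfrac12).
$$

Now use the elementary inequality $g\log g\ge g\log w-w$, with $w(x)=(2+|x-x'|)^{-2}$. The Poisson kernel has a finite logarithmic moment, so for every $x'$,

$$
-\mathcal E(\tfrac12)\le C+2\int\log(2+|x-x'|)\,\rho(x)\,dx.
$$

Averaging in $x'$ against $\rho$ gives $-\mathcal E(\frac12)\le C+2K$. ∎

Set

$$
W(t)=\log(2+R(t))+\big(tA(t)\big)^{3/4}.
$$

For $t\ge2$, Jensen's inequality gives $\int N_a(t)\,d\mu(a)\le(tA)^{3/4}$. Thus $K\le C(tA)^{3/4}$ by (5.4).

Join $x+i$ to $x'+i$ by two vertical segments and a horizontal segment at height $2+|x-x'|$. Lemma 6(a),(b) gives

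$$
|\omega(x+i)-\omega(x'+i)|\le C\big(\sqrt{Q(x)}+\sqrt{Q(x')}\big)\sqrt{\log(2+|x-x'|)}.
$$

With Lemma 8 and Cauchy–Schwarz, this yields

$$
\iint|\omega(x)-\omega(x')|\,\rho(x)\rho(x')\,dx\,dx'\le C\sqrt{DW}\qquad(t\ge2). \tag{5.9}
$$

Likewise, Lemma 8 and the $\mu$-average of (5.5) yield

$$
\int|\omega|\rho\,dx\le\frac{1+\|\omega(t_0)\|_1}t+C\int_{t_0}^tD+C\sqrt{DW}\qquad(t\ge\max(2,t_0)). \tag{5.10}
$$

### 5.4. Conclusion

Put $Y(t)=\int_0^tR$ and $B=A+Y$, so that $B'=D+R$.

**Step 1: $B$ is bounded.** Let $E=\int\rho\log\rho\,dx$. By Jensen's inequality, $E\le\log R$. By (2.1), (2.2) and (2.6),

$$
E'=-\int v\rho\,dx,\qquad E''=D-\int\rho H\theta_x\,dx\ge D-R.
$$

We claim that for some constant $C_0>0$,

$$
B\le C+C_0E'+C\sqrt{DW}\qquad(t\ge2). \tag{5.11}
$$

Suppose first that $\theta_0$ is not monotone. Then the conserved masses $c_\pm=\int\rho_\pm$ lie in $(0,1)$. Let

$$
M=\frac1{c_+}\int\omega\rho_+\,dx-\frac1{c_-}\int\omega\rho_-\,dx.
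$$

We have $M'\ge R$ by (2.2), and $|M|\le C\sqrt{DW}$ by (5.9). Hence $Y\le C+C\sqrt{DW}$. Integrating $E''\ge D-R$ gives $A\le C+E'+Y$, and (5.11) follows.

Suppose instead that $\theta_0$ is monotone. Then $\int\rho H\theta_x=0$, so $A-E'$ is constant. Since $(\int\omega\theta_x)'=R$, estimate (5.10) with $t_0=0$ gives $Y\le CA+C\sqrt{DW}$. Again (5.11) follows.

By Jensen's inequality in time,

$$
\int_2^tW\le t\log(2+B)+t(tB)^{3/4}\le Ct(tB)^{3/4}.
$$

Cauchy–Schwarz then gives $\int_2^t\sqrt{DW}\le C(tB)^{7/8}$. Put $I(t)=\int_0^tB$ and integrate (5.11):

$$
I\le Ct+C\log(2+B')+C(tB)^{7/8}\qquad(t\ge2). \tag{5.12}
$$

Suppose $B$ is unbounded. Since $B$ is nondecreasing, $I(t)/t\to\infty$. The function $I'I^{-9/8}+B'B^{-2}$ is nonnegative and integrable on $[2,\infty)$. It is therefore at most $1/t$ along a sequence of times tending to infinity. At those times,

$$
tB\le I^{9/8},\qquad B'\le B^2\le I^{9/4}.
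$$

Then (5.12) gives

$$
I\le Ct+C\log(2+I^{9/4})+CI^{63/64}=o(I),
$$

a contradiction. Hence $\int_0^\infty(D+R)\,dt<\infty$.

**Step 2: the sign of the data.** By Step 1, there are times $t_n\to\infty$ with $(D+R)(t_n)\le1/t_n$. Since $A$ is bounded, $(DW)(t_n)\le Ct_n^{-1/4}$. Apply (5.10) at $t_n$, let $n\to\infty$, and then let $t_0\to\infty$. This gives

$$
\int|\omega(X(a,t_n),t_n)|\,d\mu(a)\to0. \tag{5.13}
$$

On the open set $\{\theta_0'\ne0\}$, define $g(a,t)=\operatorname{sgn}(\theta_0'(a))\,\omega(X(a,t),t)$. By (2.1), $g_t=|\theta_0'|/X_a>0$.

Together with (5.13), this forces $g(a,1)\le0$ for $\mu$-almost every $a$. By continuity the same holds for every $a$ in this open set. Hence $g(a,0)<0$. That is,

$$
\omega_0(a)\,\theta_0'(a)<0\quad\text{whenever }\theta_0'(a)\ne0.
$$

So (1.3) fails at every point. This proves the first assertion of Theorem 2.

**Step 3: the consequences.** The set of data for which $\omega_0\theta_0'$ is positive somewhere is open, even in the uniform norm. It is dense in $C_c^\infty\times C_c^\infty$: add $\varepsilon(\varphi,\varphi)$ to $(\omega_0,\theta_0')$, where $\varphi\not\equiv0$ is a bump supported away from the data.

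If $\theta_0$ is nonconstant, then (1.3) holds for $(\omega_0,\theta_0)$ or for $(-\omega_0,\theta_0)$. By (2.3) with $c=-1$, at least one of $T_+$ and $T_-$ is finite. If $\theta_0$ is constant, then $\|\omega\|_\infty$ is conserved, and Theorem 3 gives $T_+=T_-=\infty$. ∎

The theorems say nothing about the shape of the singularities they produce. The computations in [4] suggest that more than one type of profile occurs.
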